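# $W^{1,q}$ and $W^{1,\infty}$ estimates of conforming, IPDG and HDG methods for the $p$-Laplacian on convex polyhedral domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We develop a discrete nonlinear Calderón–Zygmund theory for the $p$-Laplace equation, $1<p<\infty$, on convex polytopes in any dimension. It covers conforming finite elements, a hybrid mixed method, and interior penalty (IPDG) and hybridizable (HDG) discontinuous Galerkin methods. The polynomial degree is arbitrary, and the meshes are quasi-uniform with no acuteness condition. The nonlinear Ritz projection is shown to be stable in $W^{1,q}$ for $p-\epsilon_0<q<\infty$. A pointwise potential estimate for the discrete gradient gives a mesh-independent Lipschitz bound for sources in the Lorentz space $L^{n,1}$. For sources in $L^t$, $t>n$, the discrete gradients converge uniformly at an algebraic rate, including at critical points, edges and vertices. Finally, the Rannacher–Scott $W^{1,\infty}$ stability theorem fails for every $p\ne2$: the stability constant has the exact order $|\ln h|^{1/(p-1)}$.

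## 1. Introduction

An energy argument controls the gradient of a Galerkin approximation in one Lebesgue norm only. For the Poisson problem, the other norms are well understood. On quasi-uniform meshes of convex polygons and polyhedra, the Ritz projection satisfies
$$\|\nabla R_hu\|_{L^q(\Omega)}\le C\|\nabla u\|_{L^q(\Omega)},\qquad 1<q\le\infty. \tag{1.1}$$
This is due to Rannacher and Scott [26] and to Guzmán, Leykekhman, Rossmann and Schatz [15]; see [9] for pointwise refinements. Leng and Qiu proved logarithm-free error estimates for IPDG and HDG methods in the discrete $W^{1,\infty}$ norm [22] and in discrete $W^{1,q}$ norms [23]. All of these works rely on regularized Green's functions, and hence on linearity.

Gradient bounds matter most for nonlinear equations, where the gradient enters the coefficients. The basic example is
$$-\nabla\cdot(|\nabla u|^{p-2}\nabla u)=-\nabla\cdot F\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega. \tag{1.2}$$
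The continuous theory is extensive. It includes the $W^{1,q}$ estimates of Iwaniec [17] and DiBenedetto and Manfredi [7], the pointwise estimates of Kuusi and Mingione [21] and Breit et al. [3], and the Lipschitz bound of Cianchi and Maz'ya on convex domains [6].

The numerical analysis of (1.2), in contrast, is carried out in the energy norm and its quasi-norm variant [2, 10]. Estimates like (1.1) are available for perturbations of linear problems, such as nondegenerate equations with smooth solutions [14] and equations that are linear at infinity [25]. Neither class contains (1.2) for $p\ne2$, since every solution has a critical point. We know of no earlier mesh-independent bound for the discrete gradient in $L^\infty$, or in $L^q$ for large $q$, even for linear elements. The obstacle is that the continuous proofs differentiate the equation and test it with nonlinear functions of $\nabla u$. Neither step is available on an unstructured mesh.

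This paper proves such bounds for every $1<p<\infty$:

1. Estimate (1.1) holds for the nonlinear Ritz projection when $p-\epsilon_0<q<\infty$ (Theorem 4.1).
2. The discrete gradient obeys a pointwise potential estimate, and it is uniformly bounded for sources in $L^{n,1}$ (Theorem 4.2, Corollary 4.3).
3. The discrete gradients converge uniformly at an algebraic rate (Theorem 4.4). For conforming elements, away from critical points, the rate is that of the energy error (Corollary 4.5).
4. For $q=\infty$ and $p\ne2$, the best constant in (1.1) is comparable to $|\ln h|^{1/(p-1)}$ (Theorem 4.6).

The main step is Lemma 5.1. On a ball much larger than $h$, it approximates the discrete solution by a $p$-harmonic function. The error is small relative to the distance of the discrete solution from an affine function, uniformly in the slope of that function. The lemma therefore treats the degenerate and nondegenerate regimes together, and it carries $C^{1,\alpha}$ regularity down to the mesh scale.

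Borrowing regularity from a limit equation at large scales is the idea of Avellaneda and Lin in homogenization [1]; see [20] for equations of $p$-Laplace type. Deducing $L^q$ bounds through the sharp maximal function follows [17, 7], and Theorem 4.2 is modelled on an interior estimate in [3].

Sections 2 and 3 fix the notation, describe the methods and collect auxiliary results. Section 4 states the main results and Section 5 proves the upper bounds. Section 6 gives the example behind the lower bound, and Section 7 concludes. A boundary estimate for $p$-harmonic functions is proved in Appendix A.

## 2. Notations

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded open convex polytope. Its closed $(n-1)$-dimensional faces are called *facets*. Set $R=2\operatorname{diam}\Omega$ and $\Omega_r(x)=\Omega\cap B_r(x)$, where $B_r(x)$ is the open ball. By convexity, $|\Omega_r(x)|\approx r^n$ for $x\in\overline\Omega$ and $r\le R$. We write $\langle g\rangle_O$ for the mean of $g$ over $O$, and $\mathcal M$ for the Hardy–Littlewood maximal operator, with functions extended by zero.

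The mesh $\mathcal T_h$ is built from a conforming, shape-regular, quasi-uniform simplicial submesh. Each element $K$ is a face-connected union of a bounded number of simplices, and each mesh face is a flat union of faces of simplices. We put $h=\max_K\operatorname{diam}K$. Constants may depend on $n$, $p$, $\Omega$, the mesh regularity, the method and the exponents in the statement. They never depend on $h$.

Fix $1<p<\infty$ and let $p'=p/(p-1)$. For $m\ge n$, identify $\mathbb R^n$ with $\mathbb R^n\times\{0\}\subset\mathbb R^m$. For $\xi\in\mathbb R^m$ and $a,t\ge0$, define
$$A(\xi)=|\xi|^{p-2}\xi,\qquad V(\xi)=|\xi|^{\frac{p-2}2}\xi,$$
$$\varphi_a(t)=\int_0^t(a+s)^{p-2}s\,ds,\qquad \psi_a(t)=(a^{p-1}+t)^{p'-2}t^2 .$$

Let $T(x,r)$ be the space of gradients of affine functions that vanish on $\partial\Omega\cap B_r(x)$. It is $\mathbb R^n$ if the ball meets no facet, the normal line if it meets exactly one, and $\{0\}$ otherwise. The *excess* of a field $U$ is
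$$\Phi(U;x,r)=\min_{\xi\in T(x,r)}\Big(r^{-n}\int_{\Omega_r(x)}|V(U)-V(\xi)|^2\Big)^{1/2}.$$
A smaller ball has a larger space $T$. Hence
$$\Phi(U;y,\rho)\le(r/\rho)^{n/2}\,\Phi(U;x,r)\qquad\text{if }B_\rho(y)\subset B_r(x). \tag{2.1}$$

## 3. Conforming, IPDG and HDG methods

### 3.1. Discrete gradients

We write all methods as gradient schemes, in the spirit of [13]. Let $k\ge1$. A method uses a space $\widetilde X_h$ of pairs $v_h=(v,\widehat v)$, where $v$ is a polynomial on each element and $\widehat v$ is a polynomial of degree $k$ on each face. The subspace with $\widehat v=0$ on $\partial\Omega$ is denoted by $X_h$. Unless stated otherwise, $v|_K\in\mathcal P^k(K)$ and $\boldsymbol W(K)=\mathcal P^k(K)^n$. Define $G_hv_h|_K\in\boldsymbol W(K)$ by
$$(G_hv_h,\boldsymbol w)_K=(\nabla v,\boldsymbol w)_K+\int_{\partial K}(\widehat v-v)\,\boldsymbol w\cdot\boldsymbol n\qquad\forall\boldsymbol w\in\boldsymbol W(K). \tag{3.1}$$
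The stabilization is a vector $S_Kv_h\in\mathbb R^{m-n}$ that depends linearly on $(v-\widehat v)|_{\partial K}$. The full discrete gradient is
$$D_hv_h|_K=(G_hv_h,\,S_Kv_h):K\to\mathbb R^m .$$
We consider the following choices.

- **Conforming method.** The elements are simplices, $v$ is continuous, $\widehat v$ is its trace, and $m=n$. Thus $D_hv_h=\nabla v$.
- **Hybrid mixed method.** The elements are simplices, $\widehat v$ is independent of $v$, $\boldsymbol W(K)=\mathcal P^k(K)^n+x\mathcal P^k(K)$, and $m=n$.
- **HDG methods.** Here $\widehat v$ is independent of $v$, and $|K|\,|S_Kv_h|^2=\|\sqrt\tau\,\Pi(v-\widehat v)\|_{L^2(\partial K)}^2$, with $\Pi$ the facewise $L^2$ projection onto $\mathcal P^k$. For HDG-1, $\tau=h_K^{-1}$ on one face lying in a supporting hyperplane of $K$, and $\tau=0$ on the others. For HDG-2, $v|_K\in\mathcal P^{k+1}(K)$ and $\tau=h_K^{-1}$ on $\partial K$.
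- **IPDG method.** On interior faces, $\widehat v$ is the average of the two traces of $v$. With $c_e=2$ on interior faces and $c_e=1$ on boundary faces,
$$|K|\,|S_Kv_h|^2=\sum_{e\subset\partial K}c_e\lambda_0h_e^{-1}\|v-\widehat v\|^2_{L^2(e)}-\|G_hv_h-\nabla v\|_{L^2(K)}^2 .$$
The penalty $\lambda_0$ is so large that the last term is at most half of the sum.

In every case,
$$\|D_hv_h\|_{L^q(K)}\approx\|\nabla v\|_{L^q(K)}+h^{\frac1q-1}\|v-\widehat v\|_{L^q(\partial K)},\qquad 1\le q\le\infty. \tag{3.2}$$
By inverse estimates it suffices to check this for $q=2$. The upper bound follows from the discrete trace inequality, as does the lower bound for IPDG. For the hybrid methods, the lower bound is recorded in [23, Lemma 3.3]. In particular, a bound on $D_hv_h$ also controls the scaled jumps.

### 3.2. Discrete problems

Given $F\in L^1(\Omega;\mathbb R^m)$, we seek $u_h\in X_h$ with
$$(A(D_hu_h),D_hv_h)=(F,D_hv_h)\qquad\forall v_h\in X_h. \tag{3.3}$$
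The *nonlinear Ritz projection* $R_hu$ is the solution for $F=A(\nabla u)$. If the right-hand side of (1.2) is a function $f$, we use
$$(A(D_hu_h),D_hv_h)=(f,v)\qquad\forall v_h\in X_h. \tag{3.4}$$
Both problems minimize a strictly convex coercive functional, so they are uniquely solvable.

For $p=2$, the discontinuous schemes (3.4) are the four methods of [23]. For $p\ne2$, the hybrid mixed method is the unstabilized hybrid method of [5]. In the stabilized schemes the penalty carries the local weight $|D_hu_h|^{p-2}$, much as in [19].

### 3.3. Auxiliary results

Each $v_h\in\widetilde X_h$ is determined by independent values $v_i$ at nodes $x_i\in\overline\Omega$. For the conforming method these are the Lagrange nodes. For the other methods, each independent element or face polynomial is given the Lagrange nodes of one of its subsimplices, so different nodes may coincide as points. The *boundary nodes* are those that determine $\widehat v|_{\partial\Omega}$. Let $I_h$ be nodal interpolation, and set $N(x)=\{i:|x_i-x|\le2h\}$.

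**Lemma 3.1.** *Let $v_h\in\widetilde X_h$, and let $x$ be an interior point of an element.*

(a) *For every $c\in\mathbb R$, $\ |D_hv_h(x)|\le Ch^{-1}\max_{i\in N(x)}|v_i-c|$.*

(b) *For $i,j\in N(x)$, $\ |v_i-v_j|\le Ch\,\langle|D_hv_h|\rangle_{\Omega_{4h}(x)}$.*

(c) *If $w$ is $C^1$ on the closure of $\Omega_{2h}(x)$, then $|D_hI_hw(x)-\nabla w(x)|\le C\sup_{\Omega_{2h}(x)}|\nabla w-\nabla w(x)|$.*

(d) *Let $\boldsymbol\sigma\in C(\overline\Omega;\mathbb R^n)$ with $\nabla\cdot\boldsymbol\sigma\in L^1(\Omega)$. There is $\boldsymbol\rho_h\in L^\infty(\Omega;\mathbb R^m)$ such that*
$$-(\nabla\cdot\boldsymbol\sigma,v)=(\boldsymbol\sigma+\boldsymbol\rho_h,D_hv_h)\qquad\forall v_h\in X_h,$$
$$\|\boldsymbol\rho_h\|_{L^\infty(K)}\le C\inf_{\boldsymbol c\in\mathbb R^n}\big(\langle|\boldsymbol\sigma-\boldsymbol c|\rangle_K+\langle|\boldsymbol\sigma-\boldsymbol c|\rangle_{\partial K}\big).$$
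*For a given $v_h$, the field $\boldsymbol\sigma$ need only be defined on the closed elements where $(v,\widehat v)\ne0$.*

*Proof.* On $K$, the field $D_hv_h$ depends only on nodes of $K$ and of its neighbours, and it vanishes on constants. Thus (3.2) gives (a).

By (3.2), the values of $v$ on $K$ and of $\widehat v$ on $\partial K$ differ by at most $Ch\langle|D_hv_h|\rangle_K$. Two elements meeting the convex set $\Omega_{3h}(x)$ are joined by a chain of boundedly many face-adjacent elements meeting that set. This gives (b).

For affine $\ell$ we have $D_hI_h\ell=\nabla\ell$. Subtracting the tangent plane of $w$ at $x$ and using (a) gives (c).

For (d), integration by parts gives $-(\nabla\cdot\boldsymbol\sigma,v)=(\boldsymbol\sigma,D_hv_h)+\sum_Kb_K(v_h)$, where
$$b_K(v_h)=(\boldsymbol\sigma,\nabla v-G_hv_h)_K+\int_{\partial K}(\widehat v-v)\,\boldsymbol\sigma\cdot\boldsymbol n .$$
By (3.1), $b_K$ is unchanged when a constant is subtracted from $\boldsymbol\sigma$. By (3.2) and inverse estimates, $|b_K(v_h)|$ is therefore at most $C\|D_hv_h\|_{L^1(K)}$ times the stated infimum. The Hahn–Banach theorem now provides $\boldsymbol\rho_h|_K$. ∎

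Part (d) shows that $(F_0,D_hv_h)=0$ for $F_0\in\mathbb R^n$ and $v_h\in X_h$. Testing (3.3) with $u_h$ therefore yields
$$\|D_hu_h\|_{L^p(\Omega)}^{p-1}\le\|F-F_0\|_{L^{p'}(\Omega)}\qquad\forall F_0\in\mathbb R^n. \tag{3.5}$$

**Lemma 3.2.** *The function $\varphi_a$ is convex and satisfies $\varphi_a(2t)\le C\varphi_a(t)$. The following hold uniformly in $a,b,s,t\ge0$ and $\xi,\zeta\in\mathbb R^m$, for every $\epsilon>0$:*
$$\begin{gathered}(A(\xi)-A(\zeta))\cdot(\xi-\zeta)\approx|V(\xi)-V(\zeta)|^2\approx\varphi_{|\xi|}(|\xi-\zeta|)\approx\psi_{|\xi|}(|A(\xi)-A(\zeta)|),\\ |A(\xi)-A(\zeta)|\approx\varphi_{|\xi|}'(|\xi-\zeta|),\end{gathered} \tag{3.6}$$
$$st\le\epsilon\varphi_a(s)+C_\epsilon\psi_a(t),\qquad \varphi_a'(s)\,t\le\epsilon\varphi_a(s)+C_\epsilon\varphi_a(t), \tag{3.7}$$
$$\varphi_a(t)\le C_\epsilon\varphi_b(t)+\epsilon|a^{\frac p2}-b^{\frac p2}|^2,\qquad \psi_a(t)\le C_\epsilon\psi_b(t)+\epsilon|a^{\frac p2}-b^{\frac p2}|^2, \tag{3.8}$$
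$$\int_{\mathbb R^n}\varphi_a(\mathcal Mg)\le C\int_{\mathbb R^n}\varphi_a(|g|). \tag{3.9}$$

*Proof.* These are standard properties of shifted N-functions; see [8] for (3.6) and (3.7).

For (3.8), note that $\varphi_a(t)\approx(a+t)^{p-2}t^2$. Let $M=\max\{a,b\}$ and let $\kappa>0$ be small. If $t\ge\kappa M$ or $\min\{a,b\}\ge M/2$, then $\varphi_a(t)\le C_\kappa\varphi_b(t)$. Otherwise $\varphi_a(t)\le C\kappa^{\min\{p,2\}}M^p$ and $M^p\approx|a^{p/2}-b^{p/2}|^2$. The same argument with $p'$ in place of $p$ applies to $\psi_a$.

By the weak $(1,1)$ inequality, the left side of (3.9) is at most $C\int|g|\int_0^{2|g|}(a+t)^{p-2}\,dt\,dx$. This is bounded by the right side. ∎

The last auxiliary result concerns only the continuous problem. It is proved in Appendix A.

**Lemma 3.3.** *There is $\alpha\in(0,1)$ with the following property. Let $x\in\overline\Omega$ and $r\le R$. Let $v\in W^{1,p}(\Omega_r(x))$ be $p$-harmonic and vanish on $\partial\Omega\cap B_r(x)$. Then*
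$$\Phi(\nabla v;x,\rho)\le C(\rho/r)^\alpha\,\Phi(\nabla v;x,r),\qquad 0<\rho\le r. \tag{3.10}$$
*Moreover, $v\in C^1(\overline\Omega\cap B_r(x))$. For $\rho\le r/4$, the oscillation of $V(\nabla v)$ on $\Omega_\rho(x)$ is also bounded by the right side of (3.10).*

## 4. Main results

Unless a method is specified, the results hold for all methods of Section 3.1.

**Theorem 4.1.** *There is $\epsilon_0>0$, independent of $h$, such that for $p-\epsilon_0<q<\infty$ the solution of (3.3) satisfies*
$$\|D_hu_h\|_{L^q(\Omega)}^{p-1}\le C\|F\|_{L^{q/(p-1)}(\Omega)} .$$
*In particular, $\|D_hR_hu\|_{L^q(\Omega)}\le C\|\nabla u\|_{L^q(\Omega)}$ for all $u\in W_0^{1,q}(\Omega)$.*

To state the pointwise estimate, let $\bar p=\max\{2,p'\}$ and
$$\omega_F(x,r)=\inf_{F_0\in\mathbb R^n}\big\langle|F-F_0|^{\bar p}\big\rangle_{\Omega_r(x)}^{1/\bar p}.$$

**Theorem 4.2.** *Let $F\in L^{\bar p}(\Omega;\mathbb R^m)$. At every interior point $x$ of an element, the solution of (3.3) satisfies*
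$$|D_hu_h(x)|^{p-1}\le C\int_h^R\omega_F(x,r)\,\frac{dr}r .$$

This gives the discrete form of the Lipschitz estimate in [6].

**Corollary 4.3.** *If $f\in L^{n,1}(\Omega)$, the solution of (3.4) satisfies*
$$\|D_hu_h\|_{L^\infty(\Omega)}^{p-1}\le C\|f\|_{L^{n,1}(\Omega)} .$$

*Proof.* Let $F$ be the gradient of the Newtonian potential of $f$, so that $-\nabla\cdot F=f$. The Calderón–Zygmund inequality and interpolation give $\|\nabla F\|_{L^{n,1}(\mathbb R^n)}\le C\|f\|_{L^{n,1}}$. In particular, $F$ is continuous.

By Lemma 3.1(d), $u_h$ solves (3.3) with data $F+\boldsymbol\rho_h$. The trace and Poincaré inequalities give $|\boldsymbol\rho_h|\le Ch\langle|\nabla F|\rangle_K$ on $K$. Put $t=n\bar p/(n+\bar p)\in[1,n)$. For $r\ge h$,
$$\langle|\boldsymbol\rho_h|^{\bar p}\rangle_{\Omega_r(x)}\le Ch^{\bar p}\Big(\frac hr\Big)^n\Big(\sum_{K\subset B_{2r}(x)}\langle|\nabla F|^t\rangle_K\Big)^{\bar p/t}\le Cr^{\bar p}\langle|\nabla F|^t\rangle_{B_{2r}(x)}^{\bar p/t}.$$
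Together with the Sobolev–Poincaré inequality, this gives $\omega_{F+\boldsymbol\rho_h}(x,r)\le Cr\langle|\nabla F|^t\rangle_{B_{2r}(x)}^{1/t}$. Since $t<n$, rearrangement and Hardy's inequality yield
$$\int_0^\infty\langle|\nabla F|^t\rangle_{B_{2r}(x)}^{1/t}\,dr\le C\|\nabla F\|_{L^{n,1}}.$$
Now apply Theorem 4.2. ∎

**Theorem 4.4.** *Let $u$ solve (1.2), and assume one of the following:*

- *$F\in C^\beta(\overline\Omega;\mathbb R^n)$ with $0<\beta<1$, $u_h$ solves (3.3), and $\Lambda=[F]_{C^\beta}$;*
- *the right-hand side is $f\in L^t(\Omega)$ with $n<t<\infty$, $u_h$ solves (3.4), and $\Lambda=\|f\|_{L^t}$.*

*Then there is $\gamma>0$, independent of $h$ and of the data, such that*
$$\|D_hu_h-\nabla u\|_{L^\infty(\Omega)}\le Ch^\gamma\Lambda^{1/(p-1)} .$$

Uniform convergence allows the equation to be linearized wherever $\nabla u\ne0$.

**Corollary 4.5.** *Consider the conforming method (3.4) with $f\in C^\infty(\Omega)\cap L^\infty(\Omega)$. Let $\Omega_0$ be a compact subset of $\{x\in\Omega:\nabla u(x)\ne0\}$. For small $h$,*
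$$\|\nabla(u-u_h)\|_{L^\infty(\Omega_0)}\le C(f,\Omega_0)\Big(h^k+\inf_{v_h\in X_h}\|V(\nabla u)-V(\nabla v_h)\|_{L^2(\Omega)}\Big).$$

If $V(\nabla u)\in H^1(\Omega)$, the right side is $O(h)$ by [10]. This order is optimal for $k=1$.

*Proof.* Let $B'\Subset B''\Subset\{x\in\Omega:\nabla u\ne0\}$ be concentric balls, and put $e=u-u_h$. On $B''$, the function $u$ is smooth and the matrix $A'(\nabla u)$ is smooth and positive definite. By Theorem 4.4, for small $h$,
$$(A'(\nabla u)\nabla e,\nabla v_h)=(Q,\nabla v_h),\qquad |Q|\le C|\nabla e|^2\le Ch^\gamma|\nabla e|,$$
for all $v_h$ supported in $B''$. We apply the interior estimate of Schatz and Wahlbin for perturbed Galerkin equations [27, Theorem 1.2] to $e-\langle e\rangle_{B''}$. It gives
$$\|\nabla e\|_{L^\infty(B')}\le C\big(h^k+\|e-\langle e\rangle_{B''}\|_{L^2(B'')}+|\ln h|\,\|Q\|_{L^\infty(B'')}\big).$$
Iterating over finitely many nested balls reduces the last term to $O(h^k)$. The middle term is at most $C\|V(\nabla u)-V(\nabla u_h)\|_{L^2(\Omega)}$. This is bounded by the stated infimum, by Galerkin orthogonality, (3.6) and (3.7). Finally, cover $\Omega_0$ by finitely many balls. ∎

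The last theorem settles the endpoint $q=\infty$ of Theorem 4.1.

**Theorem 4.6.** *For $h\le\frac12$ and $u\in W_0^{1,\infty}(\Omega)$,*
$$\|D_hR_hu\|_{L^\infty(\Omega)}\le C|\ln h|^{1/(p-1)}\|\nabla u\|_{L^\infty(\Omega)}.$$
*If $p\ne2$, then for the conforming method of any degree, on every admissible mesh with $h$ small,*
$$\sup_{0\ne u\in W_0^{1,\infty}(\Omega)}\frac{\|\nabla R_hu\|_{L^\infty(\Omega)}}{\|\nabla u\|_{L^\infty(\Omega)}}\ge c\,|\ln h|^{1/(p-1)} .$$

Here $W_0^{1,\infty}(\Omega)$ consists of the Lipschitz functions that vanish on $\partial\Omega$. The upper bound is immediate from Theorem 4.2. The lower bound is proved in Section 6.

## 5. Proofs of Theorems 4.1, 4.2 and 4.4

### 5.1. Decay of the discrete excess

In this subsection $u_h$ solves (3.3) with $F\in L^{p'}(\Omega;\mathbb R^m)$.

**Lemma 5.1.** *For every $\epsilon>0$ there are $M$ and $C_\epsilon$ with the following property. Let $x_0\in\overline\Omega$, $Mh\le r\le R$, $\xi\in T(x_0,r)$ and $F_0\in\mathbb R^n$. Write $\Omega_\rho=\Omega_\rho(x_0)$ and*
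$$E=\int_{\Omega_r}|V(D_hu_h)-V(\xi)|^2 .$$
*Then there is a $p$-harmonic function $v\in W^{1,p}(\Omega_{r/2})$, vanishing on $\partial\Omega\cap B_{r/2}(x_0)$, such that*
$$\int_{\Omega_{r/2}}|V(\nabla v)-V(\xi)|^2\le CE, \tag{5.1}$$
$$\int_{\Omega_{r/4}}|V(D_hu_h)-V(\nabla v)|^2\le\epsilon E+C_\epsilon\int_{\Omega_r}\psi_{|\xi|}(|F-F_0|). \tag{5.2}$$
*The constant in (5.1) does not depend on $\epsilon$.*

*Proof.* Put $a=|\xi|$. Let $\ell$ be an affine function with gradient $\xi$ that vanishes on $\partial\Omega\cap B_r(x_0)$.

*Step 1. Construction of $v$.* The function $z_h=u_h-I_h\ell$ vanishes at the boundary nodes in $B_r(x_0)$, and $D_hz_h=D_hu_h-\xi$. Set $g(x)=\langle|D_hz_h|\rangle_{\Omega_{4h}(x)}$. For $M\ge8$, Jensen's inequality and (3.6) give
$$\int_{\Omega_{r/2}}\varphi_a(g)\le CE.$$

For each vertex $y$ of the simplicial submesh, choose a node $i(y)$ within distance $h$ of $y$. If $y\in\partial\Omega$, choose a boundary node. Let $z$ be the continuous piecewise affine function with $z(y)=z_{i(y)}$. Then $z=0$ on $\partial\Omega\cap B_{r/2}(x_0)$. By Lemma 3.1(a) and (b),
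$$|D_hz_h(x)|+|\nabla z(x)|+h^{-1}\max_{i\in N(x)}|z_i-z(x)|\le Cg(x). \tag{5.3}$$

Let $v$ be the $p$-harmonic function with $w:=\ell+z-v\in W_0^{1,p}(\Omega_{r/2})$. Testing its equation with $w$ gives
$$\int_{\Omega_{r/2}}(A(\nabla v)-A(\xi))\cdot(\nabla v-\xi)=\int_{\Omega_{r/2}}(A(\nabla v)-A(\xi))\cdot\nabla z .$$
Now (3.6), (3.7) and (5.3) imply (5.1). They also imply $\int_{\Omega_{r/2}}\varphi_a(|\nabla w|)\le CE$.

*Step 2. Choice of a layer.* Let $d(x)=r/2-|x-x_0|$. The zero extension of $w$ vanishes on a fixed fraction of $B_{2d(x)}(x)$. Hence the pointwise Hardy inequality $|w|\le Cd\,\mathcal M(|\nabla w|)$ holds a.e. in $\Omega_{r/2}$. By (3.9), the function
$$H=g+|\nabla v-\xi|+|w|/d$$
satisfies
$$\int_{\Omega_{r/2}}\varphi_a(H)\le CE. \tag{5.4}$$
Let $L$ be a large integer. The layers $\{8^{-j}r<d<8^{1-j}r\}$, $2\le j\le L+1$, are disjoint. For one of the values $\delta=8^{-j}r$, the layer $\Sigma=\Omega\cap\{\delta<d<8\delta\}$ therefore satisfies
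$$\int_\Sigma\varphi_a(H)\le CE/L. \tag{5.5}$$
Put $O=\Omega\cap\{d>\delta\}$, and note that $\Omega_{r/4}\subset O\setminus\Sigma$. We require $M\ge8^{L+2}$, so that $\delta\ge8h$.

*Step 3. Oscillation of $\nabla v$ at the mesh scale.* For $x\in O$, let
$$o_1(x)=\sup_{\Omega_{2h}(x)}|\nabla v-\nabla v(x)|,\qquad o_2(x)=\sup_{\Omega_{2h}(x)}|A(\nabla v)-A(\nabla v(x))| .$$
Apply Lemma 3.3 in $B_\delta(x)$. Since $\xi\in T(x,\delta)$, estimate (5.1) gives
$$\sup_{\Omega_{2h}(x)}|V(\nabla v)-V(\nabla v(x))|^2\le C(h/\delta)^{2\alpha}\delta^{-n}E .$$
Use (3.8) to change the shift from $a$ to $|\nabla v(x)|$, and then use (3.6). For every $\kappa>0$,
$$\varphi_a(o_1(x))+\psi_a(o_2(x))\le C_\kappa(h/\delta)^{2\alpha}\delta^{-n}E+\kappa|V(\nabla v(x))-V(\xi)|^2 .$$
Integration over $O$ yields
$$\int_O\big(\varphi_a(o_1)+\psi_a(o_2)\big)\le\big(C_{\kappa,L}M^{-2\alpha}+C\kappa\big)E. \tag{5.6}$$

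*Step 4. The test function.* Choose $0\le\eta\le1$ with $\eta=1$ where $d\ge5\delta$, $\eta=0$ where $d\le4\delta$, and $|\nabla\eta|\le C/\delta$. Define $w_h$ by the nodal values
$$w_i=\eta(x_i)\big((u_h)_i-v(x_i)\big),$$
understood as zero where $\eta(x_i)=0$. These values vanish at boundary nodes, so $w_h\in X_h$. Moreover, $w_h$ vanishes on every element not contained in $\{d>3\delta\}$.

Let $x\in O$ and $i\in N(x)$. Since $(u_h)_i-v(x_i)=z_i-(v-\ell)(x_i)$, estimate (5.3) gives
$$|(u_h)_i-v(x_i)-w(x)|\le Ch\,\big(g+|\nabla v-\xi|+o_1\big)(x).$$
Also, $|\eta(x_i)-\eta(x)|\le Ch/d(x)$ for $x\in\Sigma$, and $\eta(x_i)=\eta(x)=1$ for $x\in O\setminus\Sigma$. Lemma 3.1(a) with $c=\eta(x)w(x)$ and Lemma 3.1(c) now give, respectively,
$$|D_hw_h|\le C(H+o_1)\ \text{ in }O,\qquad |D_hw_h-(D_hu_h-\nabla v)|\le Co_1\ \text{ in }O\setminus\Sigma. \tag{5.7}$$

*Step 5. The comparison.* The field $A(\nabla v)$ is divergence free and continuous up to $\partial\Omega\cap B_{r/2}(x_0)$. By (3.3) and Lemma 3.1(d),
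$$\int_O(A(D_hu_h)-A(\nabla v))\cdot D_hw_h\le\int_O\big(|F-F_0|+Co_2\big)|D_hw_h| .$$
Comparing both terms with $A(\xi)$ shows that $|A(D_hu_h)-A(\nabla v)|\le C\varphi_a'(H)$. Hence (3.6) and (5.7) imply
$$\int_{O\setminus\Sigma}|V(D_hu_h)-V(\nabla v)|^2\le C\int_\Sigma\varphi_a(H)+C\int_O\Big(\varphi_a'(H)\,o_1+\big(|F-F_0|+o_2\big)(H+o_1)\Big).$$
Apply (3.7) with a parameter $\epsilon_1$, and insert (5.4)–(5.6). The right side is at most
$$C\Big(\frac1L+\epsilon_1\Big)E+C_{\epsilon_1}\big(C_{\kappa,L}M^{-2\alpha}+C\kappa\big)E+C_{\epsilon_1}\int_{\Omega_r}\psi_a(|F-F_0|).$$
Choose $L$ and $\epsilon_1$ first, then $\kappa$, and finally $M$. This proves (5.2). ∎

**Lemma 5.2.** *There are $\theta\in(0,\frac14]$ and $M\ge2/\theta$ with the following property. Let $x\in\overline\Omega$ and $r_j=\theta^jR$, and let $J\ge0$ be the first index with $r_J<Mh$. Put $\Phi_j=\Phi(D_hu_h;x,r_j)$, and let $\xi_j$ attain this minimum. Then, for $j<J$ and all $F_0\in\mathbb R^n$,*
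$$\Phi_{j+1}\le\tfrac14\Phi_j+C\big\langle\psi_{|\xi_j|}(|F-F_0|)\big\rangle_{\Omega_{r_j}(x)}^{1/2}, \tag{5.8}$$
$$|V(\xi_{j+1})-V(\xi_j)|\le C_1\Phi_j . \tag{5.9}$$
*At the last scale,*
$$\|V(D_hu_h)-V(\xi_J)\|_{L^\infty(\Omega\cap B_h(x))}\le C\Phi_J. \tag{5.10}$$

*Proof.* Apply Lemma 5.1 with $r=r_j$ and $\xi=\xi_j$. By (3.10) and (5.1), $\Phi(\nabla v;x,\theta r_j)\le C\theta^\alpha\Phi_j$. Thus (5.2) gives
$$\Phi_{j+1}\le\big(C\theta^\alpha+\theta^{-n/2}\epsilon^{1/2}\big)\Phi_j+C_{\epsilon,\theta}\big\langle\psi_{|\xi_j|}(|F-F_0|)\big\rangle_{\Omega_{r_j}(x)}^{1/2}.$$
Choosing $\theta$ and then $\epsilon$ proves (5.8). Estimate (5.9) follows from the triangle inequality in $L^2(\Omega_{r_{j+1}}(x))$ and (2.1).

Since $2h\le r_J<Mh$, every element $K$ meeting $B_h(x)$ lies in $B_{r_J}(x)$, and $|K|\approx r_J^n$. On $K$, the field $D_hu_h-\xi_J$ is a polynomial, so its maximum is at most $C\langle|D_hu_h-\xi_J|\rangle_K$. Jensen's inequality for $\varphi_{|\xi_J|}$ and (3.6) give (5.10). ∎

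### 5.2. Proof of Theorem 4.1

The case $q=p$ is (3.5).

*The case $q>p$.* Put $U=V(D_hu_h)$ and
$$U^\#(x)=\sup_{0<r\le R}\ \inf_{c\in\mathbb R^m}\langle|U-c|\rangle_{\Omega_r(x)} .$$
Using (2.1) for $r\ge h$ and (5.10) for $r<h$, we find $U^\#(x)\le C\max_{j\le J}\Phi_j$.

Since $0\in T(x,r_j)$, we have $|\xi_j|^p\le C\mathcal M(|U|^2)(x)$. By (3.8) with $b=0$, we have $\psi_a(t)\le\kappa a^p+C_\kappa t^{p'}$. Iterating (5.8) with $F_0=0$ therefore gives
$$U^\#\le C\|U\|_{L^2(\Omega)}+C\kappa^{1/2}\mathcal M(|U|^2)^{1/2}+C_\kappa\,\mathcal M(|F|^{p'})^{1/2}.$$
The Fefferman–Stein inequality on $\Omega$ [11] states that
$$\|U\|_{L^t(\Omega)}\le C\big(\|U^\#\|_{L^t(\Omega)}+\|U\|_{L^1(\Omega)}\big),\qquad 1<t<\infty.$$
Take $t=2q/p>2$, so that $\mathcal M$ is bounded on $L^{t/2}$. Since $U$ is bounded, the term containing $\kappa$ can be absorbed for small $\kappa$. The terms $\|U\|_{L^2}$ and $\|U\|_{L^1}$ are controlled by (3.5). This proves the estimate.

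*The case $q<p$.* We follow Iwaniec and Sbordone [18]. Let $P_h$ be the $L^2(\Omega;\mathbb R^m)$-orthogonal projection onto $D_hX_h$. The case just proved, with $p=2$, shows that $P_h$ is uniformly bounded on $L^t$ for $2\le t<\infty$. Since $P_h$ is self-adjoint, the same holds for $1<t<2$.

Fix $1<t_1<p<t_2<\infty$. We use the commutator theorem of [18]. If a linear operator $Q$ is bounded on $L^{t_1}$ and $L^{t_2}$, and $QY=0$, then for $q$ near $p$ and small $|\delta|$,
$$\|Q(|Y|^\delta Y)\|_{L^{q/(1+\delta)}}\le C|\delta|\,\|Y\|_{L^q}^{1+\delta}.$$
The constant depends only on $p$, $t_1$, $t_2$ and the two operator norms.

Take $Q=I-P_h$, $Y=D_hu_h$, $\delta=q-p$ and $Z=|Y|^\delta Y$. The exponents $q/(1+\delta)$ and $q/(p-1)$ are conjugate. By (3.3),
$$\|Y\|_{L^q}^q=(A(Y),QZ)+(F,P_hZ)\le C|q-p|\,\|Y\|_{L^q}^q+C\|F\|_{L^{q/(p-1)}}\|Y\|_{L^q}^{q-p+1}.$$
The first term on the right is absorbed when $p-q$ is small. ∎

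### 5.3. Proof of Theorem 4.2

We use the notation of Lemma 5.2, with $C_1\ge1$. Set
$$\omega_j=\omega_F(x,r_j),\qquad \mu_j=|V(\xi_j)|+2C_1\Phi_j,\qquad b_j=\mu_j^{2/p},\qquad y_j=b_j^{p-1}.$$
We claim that
$$y_{j+1}\le y_j+C\omega_j,\qquad j<J. \tag{5.11}$$

Since $b_j^{p/2}-|\xi_j|^{p/2}=2C_1\Phi_j$, estimate (3.8) allows us to replace the shift $|\xi_j|$ in (5.8) by $b_j$, at the cost of another $\frac14\Phi_j$. Moreover, $\psi_b(t)\le\big(1+(t/\omega)^{\bar p}\big)\psi_b(\omega)$ for every $\omega>0$. With the optimal $F_0$ we obtain
$$\Phi_{j+1}\le\tfrac12\Phi_j+C\psi_{b_j}(\omega_j)^{1/2}.$$
Together with (5.9), this gives $\mu_{j+1}\le\mu_j+C\psi_{b_j}(\omega_j)^{1/2}$. With $\vartheta=p'/2$, the last inequality reads
$$y_{j+1}^\vartheta\le y_j^\vartheta+C(y_j+\omega_j)^{\vartheta-1}\omega_j .$$
For $C'\ge1$ and $\vartheta_0=\min\{1,\vartheta\}$, we have the elementary bounds
$$(y+C'\omega)^\vartheta-y^\vartheta\ge\vartheta_0(y+C'\omega)^{\vartheta-1}C'\omega\ge\vartheta_0\,(C')^{\vartheta_0}(y+\omega)^{\vartheta-1}\omega .$$
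Taking $C'$ large proves (5.11).

At the largest scale $\xi_0=0$, so (3.5) gives $y_0\le C\omega_0$. At the smallest scale, (5.10) gives $|D_hu_h(x)|^{p-1}\le Cy_J$. Summing (5.11), we get
$$|D_hu_h(x)|^{p-1}\le C\omega_0+C\sum_{1\le j<J}\omega_j .$$
Finally, $\omega_0=\omega_F(x,r)$ for $R/2<r<R$, and $\omega_j\le C\omega_F(x,r)$ for $r_j<r<2r_j$. These intervals are disjoint subsets of $(h,R)$, so the sum is bounded by the stated integral. ∎

### 5.4. Proof of Theorem 4.4

By homogeneity we may take $\Lambda=1$. In the second case, let $F$ be the gradient of the Newtonian potential of $f$, which is $C^\beta$ with $\beta=1-n/t$, and use Lemma 3.1(d). In both cases, $u_h$ solves (3.3) with data $F_h$ satisfying $\|F_h-F\|_{L^\infty}\le Ch^\beta$.

It follows that $\omega_{F_h}(x,r)\le Cr^\beta$ for $r\ge h$. Theorem 4.2 gives $|D_hu_h|\le C$, and hence $|\xi_j|\le C$. With $F_0=F(x)$, estimate (5.8) becomes
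$$\Phi_{j+1}\le\tfrac14\Phi_j+Cr_j^{\beta\min\{1,p'/2\}}.$$
Thus $\Phi_j\le Cr_j^{\gamma_1}$ for some $\gamma_1>0$. By (5.9) and (5.10), $|V(D_hu_h(x))-V(\xi_j)|\le Cr_j^{\gamma_1}$ for all $j\le J$.

If $|x-x'|\le r_j/2$, the sets $\Omega_{r_j}(x)$ and $\Omega_{r_j}(x')$ overlap in a set of measure at least $cr_j^n$. The vectors $V(\xi_j)$ belonging to $x$ and $x'$ then differ by at most $Cr_j^{\gamma_1}$. Consequently,
$$|V(D_hu_h(x))-V(D_hu_h(x'))|\le C(h+|x-x'|)^{\gamma_1}. \tag{5.12}$$

Conforming approximations converge to $u$ in $W^{1,p}(\Omega)$. Letting $h\to0$ in (5.12) for that method shows that $V(\nabla u)\in C^{\gamma_1}(\overline\Omega)$, with bounded norm. Hence $\nabla u$ and the divergence-free field $\boldsymbol\sigma=A(\nabla u)-F$ are Hölder continuous on $\overline\Omega$.

Now return to any of the methods, and put $w_h=u_h-I_hu\in X_h$. Then $|D_hw_h|\le C$, and
$$(A(D_hu_h)-A(\nabla u),D_hw_h)=(F_h-F,D_hw_h)-(\boldsymbol\sigma,D_hw_h).$$
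By Lemma 3.1(d), the right side is $O(h^{\gamma_2})$ for some $\gamma_2\in(0,1)$. By Lemma 3.1(c), after decreasing $\gamma_2$, we also have $D_hw_h=D_hu_h-\nabla u+O(h^{\gamma_2})$. Hence (3.6) gives
$$\|V(D_hu_h)-V(\nabla u)\|_{L^2(\Omega)}^2\le Ch^{\gamma_2}.$$
Averaging over $\Omega_r(x)$ and using (5.12), we obtain for $h\le r\le R$
$$\|V(D_hu_h)-V(\nabla u)\|_{L^\infty(\Omega)}\le C\big(r^{\gamma_1}+r^{-n/2}h^{\gamma_2/2}\big).$$
Take $r=R(h/R)^{\gamma_2/(2n)}$. Since $V^{-1}$ is Hölder continuous on bounded sets, the theorem follows. ∎

## 6. An example: sharpness of the logarithm

We prove the lower bound in Theorem 4.6. The method is conforming, and we may assume $0\in\Omega$.

*Step 1. Bounded data with a large discrete gradient.* Let
$$\lambda(x)=1+\ln\frac R{\sqrt{|x|^2+h^2}}.$$
On $\Omega$ we have $\lambda\ge1$ and $|D^j\lambda|\le C(|x|+h)^{-j}$ for $j=1,2$. In particular, $\lambda$ varies by $O(1)$ on each element. Fix $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $0$, and put
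$$w=\chi\,x_1\lambda^{1/(p-1)},\qquad w_h=I_hw .$$
Near the origin, differentiation gives
$$|\nabla w-\lambda^{1/(p-1)}\boldsymbol e_1|+h|D^2w|\le C\lambda^{1/(p-1)-1}.$$
The same bound holds elsewhere, because $\lambda\approx1$ there. Therefore, throughout $\Omega$,
$$\nabla w_h=\lambda^{1/(p-1)}\big(\boldsymbol e_1+O(1/\lambda)\big),\qquad A(\nabla w_h)=\lambda\boldsymbol e_1+O(1).$$
The smooth field
$$\boldsymbol\sigma=\big(\partial_2(x_2\lambda),\,-\partial_1(x_2\lambda),\,0,\dots,0\big)$$
is divergence free and also equals $\lambda\boldsymbol e_1+O(1)$. Thus $w_h$ solves (3.3) with data $F^*=A(\nabla w_h)-\boldsymbol\sigma$. For small $h$,
$$\|F^*\|_{L^\infty}\le C_*,\qquad \|\nabla w_h\|_{L^\infty}\ge c\,|\ln h|^{1/(p-1)}. \tag{6.1}$$

*Step 2. Bounded fields are limits of fluxes.* We use a standard lamination. Let $\zeta\ge0$ be the $1$-periodic function with $\zeta(0)=0$, slope $1$ on $(0,\frac13)$ and slope $-\frac12$ on $(\frac13,1)$. The mean of $|\zeta'|^{p-2}\zeta'$ is
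$$c_p=\tfrac13\big(1-2^{2-p}\big),$$
which is nonzero exactly when $p\ne2$. For a cube $Q\subset\Omega$ and $|\boldsymbol b|\le1$, define
$$u_j(x)=\min\big\{j^{-1}\zeta(j\,\boldsymbol b\cdot x),\ \operatorname{dist}(x,\mathbb R^n\setminus Q)\big\}.$$
Then $u_j$ vanishes outside $Q$, $|\nabla u_j|\le1$, and $A(\nabla u_j)\to c_pA(\boldsymbol b)\mathbf 1_Q$ weakly-$*$ in $L^\infty$. As $\boldsymbol b$ ranges over the unit ball, $c_pA(\boldsymbol b)$ covers the ball of radius $|c_p|$.

Now add such functions over disjoint cubes, and approximate in $L^1$ by piecewise constant fields. This shows that every $F$ with $\|F\|_{L^\infty}\le|c_p|$ is a weak-$*$ limit of fluxes $A(\nabla u_j)$, with $u_j\in W_0^{1,\infty}(\Omega)$ and $|\nabla u_j|\le1$.

*Step 3. Conclusion.* Apply Step 2 to $F=(|c_p|/C_*)F^*$. On the fixed mesh, the solution of (3.3) depends continuously on finitely many moments of $F$. By homogeneity,
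$$R_hu_j\to(|c_p|/C_*)^{1/(p-1)}\,w_h\qquad\text{in }X_h.$$
The lower bound now follows from (6.1). ∎

## 7. Conclusions

Conforming and discontinuous Galerkin approximations of the $p$-Laplacian on convex polytopes inherit the $W^{1,q}$, Lipschitz and gradient Hölder estimates of the continuous problem, without logarithmic factors. The $W^{1,\infty}$ stability of the Ritz projection, on the other hand, is special to $p=2$.

Several questions remain open. The rate $\gamma$ in Theorem 4.4 is not claimed to be optimal. For $p\ne2$, Theorem 4.1 reaches only slightly below $q=p$, so it does not cover general measure data. Schemes with a separate unweighted penalty of order $p$, such as that of [4], fall outside Section 3.1.

## Appendix A. Proof of Lemma 3.3

We use the comparison principle, local boundedness, boundary continuity and Caccioppoli's inequality for the $p$-Laplacian [16]. We also use the interior decay estimate [12, Theorem 6.4]. It states that if $v$ is $p$-harmonic in a ball $B_r$, then for concentric balls and some $\alpha_0>0$,
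$$\big\langle|V(\nabla v)-\langle V(\nabla v)\rangle_{B_\rho}|^2\big\rangle_{B_\rho}\le C(\rho/r)^{2\alpha_0}\big\langle|V(\nabla v)-\langle V(\nabla v)\rangle_{B_r}|^2\big\rangle_{B_r}. \tag{A.1}$$

Let $d_1\le d_2$ be the distances from $x$ to the two nearest facets. By (2.1), it suffices to prove (3.10) when $\rho$ and $r$ lie in the same one of the intervals $(0,d_1]$, $(d_1,d_2]$, $(d_2,R]$. Again by (2.1), we may assume that $\rho/r$ is small.

*Case 1: $r\le d_1$.* This is (A.1).

*Case 2: $d_1<\rho\le r\le d_2$.* In $B_r(x)$, the domain coincides with a half-space. Let $x'$ be the boundary point nearest to $x$. Then
$$B_\rho(x)\subset B_{2\rho}(x')\subset B_{r/2}(x')\subset B_r(x).$$
The odd reflection of $v$ is $p$-harmonic in $B_{r/2}(x')$. The means of $V(\nabla v)$ over balls centred at $x'$ are normal vectors, and $|V(\nabla v)-V(\xi)|$ is even for every normal $\xi$. Thus (A.1) gives (3.10).

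*Case 3: $d_2<\rho$.* Here $T(x,\rho)=T(x,r)=\{0\}$. Let $\ell_1,\ell_2$ be the signed distances to the hyperplanes of the two facets, positive in $\Omega$, and let $\nu_i=\nabla\ell_i$. If the hyperplanes are parallel, then $\rho\ge c(\Omega)$ and (2.1) suffices. Otherwise they have a common point $y$ with $|y-x|\le C\rho$.

Extend $v$ by zero to $B_r(x)$. Then $v^+$ and $v^-$ are continuous $p$-subsolutions there, and they vanish on a fixed fraction of the ball. Put $\Lambda_0=\Phi(\nabla v;x,r)^{2/p}$. Local boundedness and Poincaré's inequality give $|v|\le Cr\Lambda_0$ in $B_{r/2}(y)$.

Let $L(t)$ be the least constant such that
$$|v|\le L(t)\,\min\{\ell_1^+,\ell_2^+\}\quad\text{in }B_t(y).$$
Compare $v^\pm$ with radial $p$-harmonic functions on annuli whose inner balls lie in $\{\ell_i<0\}$ and touch $\{\ell_i=0\}$. This gives $L(r/4)\le C\Lambda_0$.

We next improve the slope by a barrier argument of the kind used in [24]. We claim that there are $\theta_0,c\in(0,1)$ with
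$$L(\theta_0t)\le(1-c)L(t),\qquad t\le r/4. \tag{A.2}$$
By scaling, assume $y=0$, $t=1$ and $L(1)=1$. Put $\kappa=1-(\nu_1\cdot\nu_2)^+>0$ and $\theta_0=\kappa/24$. Let $z\in B_{\theta_0}(0)$ with $\ell_1(z)>0$. Let $z'$ be its projection onto $\{\ell_1=0\}$, and set $z_0=z'+\nu_1/3$. Then
$$B_{1/3}(z_0)\subset B_1(0)\cap\{\ell_1>0\},\qquad \ell_1-\ell_2^+\ge\kappa/3-4\theta_0=\kappa/6\quad\text{on }\overline{B_{\theta_0}(z_0)} .$$

Let $\phi=|\cdot-z_0|^{-b}-3^b$. Choose $b\ge1$ so large that $\operatorname{tr}(\mathsf A\,D^2\phi)\ge0$ for all symmetric matrices $\mathsf A$ with eigenvalues between $\min\{1,p-1\}$ and $\max\{1,p-1\}$. For small $c>0$, the function $\ell_1-c\phi$ has nonvanishing gradient on the annulus $\theta_0\le|\cdot-z_0|\le\frac13$. It is therefore a classical $p$-supersolution there.

This function dominates $|v|$ on the outer sphere, where $\phi=0$. It also does so on the inner sphere, provided $c\,\theta_0^{-b}\le\kappa/6$. The point $z$ lies in the annulus, and $|z-z_0|=\frac13-\ell_1(z)$ gives $\phi(z)\ge\ell_1(z)$. By comparison, $|v(z)|\le(1-c)\ell_1(z)$. Exchanging $\ell_1$ and $\ell_2$ proves (A.2).

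Iterating (A.2) gives $|v|\le C\rho(\rho/r)^{\alpha_1}\Lambda_0$ in $B_{2\rho}(x)$, for some $\alpha_1>0$. Caccioppoli's inequality then yields
$$\Phi(\nabla v;x,\rho)^{2/p}\le C(\rho/r)^{\alpha_1}\Lambda_0 .$$
This completes the proof of (3.10).

Finally, apply (3.10) at nearby centres in $\overline\Omega$ and use (2.1). Campanato's characterization of Hölder continuity gives the oscillation bound for $V(\nabla v)$. Since $V$ is a homeomorphism, $\nabla v$ is continuous up to $\partial\Omega\cap B_r(x)$. ∎
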